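\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\newword}[1]{\textbf{\emph{#1}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Dm}{\mathfrak{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\key}{\kappa}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\Inv}{\mathrm{Inv}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\sh}[1]{\langle #1 \rangle}
\newcommand{\pr}[2]{\langle #1, #2 \rangle}

\title[Demazure flags]{Demazure flags for Kac--Moody algebras and specialized nonsymmetric Macdonald polynomials}
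\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Demazure module, Demazure flag, Kac--Moody algebra, nonsymmetric Macdonald polynomial}

\begin{document}

\begin{abstract}
We prove Kumar's conjecture that affine Demazure modules have finite Demazure flags, in all types, at all levels and over the integers. More generally, for any Kac--Moody algebra, symmetrizable or not, we show that twisting a Demazure module by a dominant weight, or restricting it to a Levi subalgebra, gives a module with a Demazure flag. The first statement answers a question of Joseph. The flags are indexed by explicit paths, and they arise by extending Demazure functors to real weights and crossing one wall at a time. As an application, we show that nonsymmetric Macdonald polynomials at $t=0$ are Demazure characters of level $1/r$ for the untwisted affine algebras of lacing number $r$. Hence they expand positively into finite Demazure characters.
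\end{abstract}

\maketitle

%
\section{Introduction}
%
\label{sec:introduction}

Cherednik \cite{Che95} attached nonsymmetric Macdonald polynomials $E_{\xi}(x;q,t)$ to affine root systems. Sanderson \cite{San00} identified their specializations at $t=0$ with level one affine Demazure characters in type A, and Ion \cite{Ion03} did the same in the remaining simply-laced types and in the twisted types. In the untwisted types B, C, F and G, level one Demazure modules are in general too small for this identity to hold. For these types Lenart, Naito, Sagaki, Schilling and Shimozono \cite{LNSSS17} gave an interpretation at level zero.

Assaf \cite{Ass18} expanded the type A polynomials $E_{\xi}(x;q,0)$ positively into finite Demazure characters. Assaf and Gonz\'alez \cite{AG21,AG20} explained this expansion by realizing level one affine Demazure crystals on semistandard key tabloids, where the finite Demazure crystals appear once the $0$-edges are erased. Blasiak, Morse and Pun \cite{BMP20} extended the decomposition of crystals to higher levels. The paper \cite{AG20} records a conjecture of Kumar about the modules themselves: in any type, an affine Demazure module should have a filtration whose quotients are finite Demazure modules.

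Joseph \cite[\S5.8]{Jos85} asked a stronger question, namely whether the twist of a Demazure module by a dominant weight has a filtration by Demazure modules. Polo \cite{Pol89} and Mathieu \cite{Mat90} showed that it does in finite type. Lakshmibai, Littelmann and Magyar \cite{LLM02} and Joseph \cite{Jos03} proved the analog for crystals. Joseph \cite{Jos06} then used the positivity of canonical bases to treat modules for simply-laced Kac--Moody algebras, and this approach needs a symmetric Cartan matrix. Gupta, Raghavan and Viswanath \cite{GRV26} recently stated the expectation that this hypothesis can be removed. Kato \cite{Kat22} proved Kumar's conjecture over $\C$ for twisted affinizations, which adds $A_{2n-1}^{(2)}$, $D_{n+1}^{(2)}$, $E_6^{(2)}$ and $D_4^{(3)}$ to the simply-laced types. His argument relies on a property that fails for general affine Lie algebras.

In this paper, we answer Joseph's question for every generalized Cartan matrix, symmetrizable or not (Theorem~\ref{thm:main}). We deduce that the restriction of any Demazure module to any standard Levi subalgebra has a Demazure flag (Theorem~\ref{thm:levi}), which includes Kumar's conjecture in full. The flags are defined over $\Z$, so they exist in every characteristic, and we list their quotients explicitly.

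The proof treats the twist as a continuous motion. We define a Demazure module for every \emph{real} weight in the Tits cone. Along a generic line in a dominant direction, such a module either stays the same or breaks into two modules of the same kind. The geometry needed for this takes place in rank at most two, so the argument also gives a short proof of Mathieu's theorem in finite type. Several ingredients have precedents. On characters, our functors act by truncated divided differences of the kind introduced by Sahi, Stokman and Venkateswaran \cite{SSV22}. Our indexing sets are a version of the alcove model of Lenart and Postnikov \cite{LP08}, and thus of Littelmann's paths \cite{Lit94}, used as in the Chevalley formula of Pittie and Ram \cite{PR99}. Feigin and Makedonskyi \cite{FM17} decompose generalized Weyl modules one root at a time in a similar way.

Real weights also extend the theorem of Sanderson and Ion to the missing types. Let $r=2$ for $B_n^{(1)}$, $C_n^{(1)}$ and $F_4^{(1)}$, let $r=3$ for $G_2^{(1)}$, and let $r=1$ otherwise. Leaving aside $A_{2n}^{(2)}$, we prove that the polynomials $E_{\xi}(x;q,0)$ are the Demazure characters of real level $k>0$ if and only if $k\leq 1/r$ (Theorem~\ref{thm:mac}). Raising the level then gives positive expansions into Demazure characters of each higher level, and finally into finite Demazure characters (Corollary~\ref{cor:key}). For antidominant $\xi$, the level one expansion is the character form of a theorem of Naoi \cite{Nao12} on local Weyl modules. We work with enveloping algebras throughout, and do not address the quantum analog that Joseph also obtains in simply-laced types.

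%
\section{Demazure modules}
%
\label{sec:modules}

Fix a generalized Cartan matrix with finite index set $I$. Realize it by a lattice $P$ with linearly independent simple roots $\alpha_i\in P$, simple coroots $\alpha_i^{\vee}\in\mathrm{Hom}(P,\Z)$, and weights $\omega_i\in P$ with $\pr{\omega_i}{\alpha_j^{\vee}}=\delta_{ij}$. Let $\g$ be the Kac--Moody algebra given by the Chevalley--Serre relations, with Weyl group $W$, root lattice $Q$, and $Q^+=\sum_i\Z_{\geq 0}\alpha_i$. For $\chi\in P_{\R}=P\otimes\R$ we write $\chi_i=\pr{\chi}{\alpha_i^{\vee}}$, and we call $\chi$ \newword{dominant} if every $\chi_i\geq 0$. The dominant elements of $P$ form the set $P^+$.

Roots and coroots are real unless we say otherwise. For $w\in W$, let $\Inv(w)$ be the set of positive roots $\gamma$ with $w\gamma<0$, and write $v\lessdot w$ for a cover in Bruhat order. For a word $\bi=(i_1,\ldots,i_{\ell})$, set
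\begin{equation}\label{eq:gamma}
  s_{\bi}=s_{i_1}\cdots s_{i_{\ell}}
  \qquad\text{and}\qquad
  \gamma_k=s_{i_{\ell}}\cdots s_{i_{k+1}}\alpha_{i_k}.
\end{equation}
Deleting the $k$th letter gives a word $\bi\setminus k$ with product $s_{\bi}s_{\gamma_k}$. If $\bi$ is a reduced word for $w$, then the $\gamma_k$ list $\Inv(w)$ without repetition, and $\bi\setminus k$ is reduced if and only if $ws_{\gamma_k}\lessdot w$.

Let $U^+$ and $U^-$ be the rings generated by the divided powers of the Chevalley generators $e_i$ and $f_i$, respectively. For $\mu\in P^+$, let $V^{\mu}$ be the maximal integrable $\g$-module of highest weight $\mu$; it is irreducible when $\g$ is symmetrizable. The \newword{Demazure module} $V^{\mu}_w$ is the graded $U^+$-submodule generated by a nonzero vector of weight $w\mu$. It is a lattice in the usual complex Demazure module, and Demazure modules over any commutative ring are obtained from it by extending scalars. A \newword{Demazure flag} of a graded $U^+$-module is a finite filtration by graded submodules whose quotients are Demazure modules.

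For a graded module $M$, let $M\sh{\chi}$ denote $M$ with all weights increased by $\chi$. Thus $M\sh{\chi}=\Z_{\chi}\otimes M$, where $\Z_{\chi}$ has rank one and weight $\chi$. If $M$ is a graded $U^-$-module that is free of finite rank over $\Z$, its \newword{dual} $M^{\vee}$ is the $U^+$-module $\mathrm{Hom}(M,\Z)$ with the same weights, on which $e_i$ acts as the transpose of $f_i$.

We use Mathieu's group schemes over $\Z$ \cite{Mat88,Mat89}; see also \cite[\S3]{Rou16}. Let $B$ be the \emph{negative} Borel group scheme. A $B$-module that is finitely generated over $\Z$ is the same as a $P$-graded $U^-$-module that is finitely generated over $\Z$. When $J\subseteq I$ generates a finite subgroup $W_J$, there is a parabolic group scheme $G_J\supseteq B$, and $G_J/B$ is the flag scheme of its reductive Levi factor. In particular $G_i/B=\mathbb{P}^1_{\Z}$. A $B$-module $M$ gives a sheaf $\cL(M)$ on $G_J/B$, whose cohomology computes the derived functors of induction \cite[I.5]{Jan03}.

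Let $\mathsf{D}$ be the derived category of complexes of $B$-modules with bounded, finitely generated cohomology. The \newword{Demazure functor} $\Dm_J:\mathsf{D}\to\mathsf{D}$ is $R\Ind_B^{G_J}$ followed by restriction to $B$. We put $\Dm_{\bi}=\Dm_{i_1}\cdots\Dm_{i_{\ell}}$. For a module $M$, the complex $\Dm_{\bi}M$ computes the cohomology of $\cL(M)$ on the Bott--Samelson scheme $Z_{\bi}=G_{i_1}\times^B\cdots\times^BG_{i_{\ell}}/B$. The following properties are standard.

\begin{proposition}\label{prop:basic}
  Let $M\in\mathsf{D}$.
  \begin{enumerate}
  \item[(a)] If $\eta\in P$ and $\eta_i=0$, then $\Dm_i(M\sh{\eta})\cong(\Dm_iM)\sh{\eta}$.
  \item[(b)] If $M$ is a complex of $G_i$-modules, then $\Dm_iM\cong M$ and $\Dm_i(M\sh{-\omega_i})=0$.
  \item[(c)] There is a distinguished triangle $\Dm_i(M\sh{-\omega_i})\sh{s_i\omega_i}\to\Dm_iM\to M$.
  \item[(d)] If $J=\{i,j\}$, the group $W_J$ is finite, and $\bi$ is a reduced word for its longest element, then $\Dm_{\bi}M\cong\Dm_JM$.
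  \end{enumerate}
\end{proposition}

\begin{proof}
  Parts (a) and (b) follow from the tensor identity and the cohomology of $\cO$ and $\cO(-1)$ on $\mathbb{P}^1_{\Z}$. For (c), the line bundle $\cL(\Z_{\omega_i})=\cO(1)$ has a $B$-semi-invariant section of weight $s_i\omega_i$ that cuts out the base point. For an injective module $M$, the module $M\sh{-\omega_i}$ is also injective, so multiplication by this section gives a natural exact sequence
  \[ 0\to \Ind_B^{G_i}(M\sh{-\omega_i})\sh{s_i\omega_i}\to\Ind_B^{G_i}M\to M\to 0 . \]
  Apply this to an injective resolution. For (d), adjunction gives a morphism $\Dm_JM\to\Dm_{\bi}M$, which on cohomology is pullback along $\theta:Z_{\bi}\to G_J/B$. The map $\cO\to R\theta_*\cO$ is an isomorphism over every algebraically closed field \cite[\S3.3]{BK05}, and hence over $\Z$ by base change and Nakayama's lemma. The projection formula completes the proof.
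\end{proof}

We need the theorem of Kumar and Mathieu only over $\C$, and only to recognize the modules we construct. See \cite[\S\S8.1--8.2]{Kum02} for an account.

\begin{theorem}[\cite{Kum87,Mat88}]\label{thm:KM}
  For any generalized Cartan matrix, any $\mu\in P^+$ and any reduced word $\bi$ for $w$, the dual of $H^0(Z_{\bi,\C},\cL(\C_{\mu}))$ is isomorphic to $V^{\mu}_w\otimes\C$.
\end{theorem}

%
\section{Real weights}
%
\label{sec:real}

We now allow shifts $M\sh{\chi}$ with $M\in\mathsf{D}$ and $\chi\in P_{\R}$. These objects form a copy $\mathsf{D}_{\chi}$ of the category $\mathsf{D}$ that depends only on the coset $\chi+P$. Given $i$, each of its objects can be written as such a shift with $0\leq\chi_i<1$, by absorbing a multiple of $\omega_i$ into $M$.

\begin{definition}\label{def:real}
  The \newword{real Demazure functor} $\Dm_i:\mathsf{D}_{\chi}\to\mathsf{D}_{s_i\chi}$ is given by
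  \[ \Dm_i(M\sh{\chi})=(\Dm_iM)\sh{s_i\chi}\qquad\text{for } M\in\mathsf{D} \text{ and } 0\leq\chi_i<1 . \]
\end{definition}

Two choices of $\chi$ differ by some $\eta\in P$ with $\eta_i=0$, so $\Dm_i$ is well-defined by Proposition~\ref{prop:basic}(a). It preserves distinguished triangles. To compare different cosets, we shift back to $\mathsf{D}$ and set
\[ \Dm_{\bi}^{\chi}M=\Dm_{\bi}(M\sh{\chi})\sh{-s_{\bi}\chi} \]
for any word $\bi$, any $\chi\in P_{\R}$ and any $M\in\mathsf{D}$. Directly from the definitions,
\begin{equation}\label{eq:compose}
  \Dm_{\bi\bj}^{\chi}\cong\Dm_{\bi}^{s_{\bj}\chi}\,\Dm_{\bj}^{\chi}
  \qquad\text{and}\qquad
  \Dm_i^{\chi}M\cong\Dm_i(M\sh{m\omega_i})\sh{-ms_i\omega_i},\quad m=\lfloor\chi_i\rfloor .
\end{equation}
We call the integers $\lfloor\pr{\chi}{\gamma_k^{\vee}}\rfloor$, with $\gamma_k$ as in \eqref{eq:gamma}, the \newword{floors} of $\chi$ along $\bi$.

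\begin{lemma}\label{lem:floors}
  Let $\bi$ be any word, and let $M\in\mathsf{D}$.
  \begin{enumerate}
  \item[(a)] Up to isomorphism, the functor $\Dm_{\bi}^{\chi}$ depends only on the floors of $\chi$.
  \item[(b)] Suppose $\pr{\chi}{\gamma_k^{\vee}}\in\Z$, and the floors of $\chi'$ are obtained from those of $\chi$ by lowering the $k$th by one. Then there is a distinguished triangle
    \[ \Dm_{\bi}^{\chi'}M\longrightarrow\Dm_{\bi}^{\chi}M\longrightarrow\Dm_{\bi\setminus k}(M\sh{\chi})\sh{-s_{\bi}\chi}. \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  Part (a) is immediate from \eqref{eq:compose}. For (b), write $\bi=\mathbf{a}\,i\,\mathbf{b}$ with $i$ in position $k$. Let $m=\pr{\chi}{\gamma_k^{\vee}}=(s_{\mathbf{b}}\chi)_i$ and $N=\Dm_{\mathbf{b}}^{\chi}M\cong\Dm_{\mathbf{b}}^{\chi'}M$. Apply Proposition~\ref{prop:basic}(c) to $N\sh{m\omega_i}$ and shift by $-ms_i\omega_i$. By \eqref{eq:compose}, this gives a triangle
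  \[ \Dm_i^{s_{\mathbf{b}}\chi'}N\longrightarrow\Dm_i^{s_{\mathbf{b}}\chi}N\longrightarrow N\sh{m\alpha_i}. \]
  Now apply $\Dm_{\mathbf{a}}^{s_is_{\mathbf{b}}\chi}\cong\Dm_{\mathbf{a}}^{s_is_{\mathbf{b}}\chi'}$. The first two terms become $\Dm_{\bi}^{\chi'}M$ and $\Dm_{\bi}^{\chi}M$. Since $m\alpha_i+s_is_{\mathbf{b}}\chi=s_{\mathbf{b}}\chi$, the third becomes $\Dm_{\mathbf{a}}(N\sh{s_{\mathbf{b}}\chi})\sh{-s_{\bi}\chi}$, and $N\sh{s_{\mathbf{b}}\chi}=\Dm_{\mathbf{b}}(M\sh{\chi})$.
\end{proof}

On integral weights $\Dm_i$ is idempotent. Away from them it squares to zero.

\begin{lemma}\label{lem:square}
  If $X\in\mathsf{D}_{\chi}$ and $\chi_i\notin\Z$, then $\Dm_i\Dm_iX=0$.
\end{lemma}

\begin{proof}
  Write $X=M\sh{\chi}$ with $0<\chi_i<1$. Then $\Dm_iX=(\Dm_iM)\sh{-\omega_i}\sh{s_i\chi+\omega_i}$, and $(s_i\chi+\omega_i)_i=1-\chi_i$ lies between $0$ and $1$. So $\Dm_i\Dm_iX$ is a shift of $\Dm_i((\Dm_iM)\sh{-\omega_i})$, which vanishes by Proposition~\ref{prop:basic}(b).
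\end{proof}

These two lemmas carry the braid relations from integral weights to real ones.

\begin{theorem}\label{thm:braid}
  If $\bi$ and $\bj$ are reduced words for the same element of $W$, then $\Dm_{\bi}X\cong\Dm_{\bj}X$ for every $\chi\in P_{\R}$ and every $X\in\mathsf{D}_{\chi}$.
\end{theorem}

\begin{proof}
  Reduced words are connected by braid moves, so we may assume that $\bi$ and $\bj$ are the two alternating words, of length $\ell$, for the longest element of a finite group $W_J$ with $J=\{i,j\}$. Write $X=M\sh{\chi}$ with $0\leq\chi_i,\chi_j<1$. By symmetry it is enough to show $\Dm_{\bi}^{\chi}M\cong\Dm_JM$.

  Increasing $\chi_i$ and $\chi_j$ slightly does not change the floors, so we may assume that they are positive with irrational ratio. Consider $\Dm_{\bi}^{\tau\chi}M$ for $0\leq\tau\leq 1$. At $\tau=0$ it is $\Dm_JM$ by Proposition~\ref{prop:basic}(d). The floors of $\tau\chi$ are weakly increasing and right continuous in $\tau$, and they jump only at the finitely many $\tau>0$ for which some $\pr{\tau\chi}{\gamma_k^{\vee}}$ is an integer. This $k$ is unique, for otherwise $\tau\chi_i$ and $\tau\chi_j$ would both be rational. Moreover $1<k<\ell$, because $\gamma_1$ and $\gamma_{\ell}$ are the simple roots $\alpha_i,\alpha_j$ in some order.

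  The word $\bi\setminus k$ therefore has equal adjacent letters $i_{k-1}=i_{k+1}$. In computing $\Dm_{\bi\setminus k}(M\sh{\tau\chi})$, these two functors act on an object of $\mathsf{D}_{\eta}$ with $\eta=s_{i_{k+2}}\cdots s_{i_{\ell}}\tau\chi$, and $\eta_{i_{k+1}}=\pr{\tau\chi}{\gamma_{k+1}^{\vee}}$ is not an integer. The result is zero by Lemma~\ref{lem:square}. By Lemma~\ref{lem:floors}, the object $\Dm_{\bi}^{\tau\chi}M$ does not change at the jump, so it is independent of $\tau$.
\end{proof}

For $w\in W$ and \emph{any} $\nu\in P_{\R}$, we may now define, up to isomorphism,
\[ \nabla_w(\nu)=\Dm_{\bi}\,\Z_{\nu}, \]
where $\bi$ is a reduced word for $w$. The next theorem describes how this complex varies with $\nu$.

\begin{theorem}\label{thm:wall}
  Let $w\in W$ and $\nu,\nu'\in P_{\R}$.
  \begin{enumerate}
  \item[(a)] If $\lfloor\pr{\nu}{\gamma^{\vee}}\rfloor=\lfloor\pr{\nu'}{\gamma^{\vee}}\rfloor$ for all $\gamma\in\Inv(w)$, then $\nabla_w(\nu')\sh{w\nu-w\nu'}\cong\nabla_w(\nu)$.
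  \item[(b)] Suppose $\pr{\nu}{\gamma^{\vee}}\in\Z$ for exactly one $\gamma\in\Inv(w)$. Suppose that passing from $\nu$ to $\nu'$ lowers the floor for this $\gamma$ by one and preserves the floors for the rest of $\Inv(w)$. Then there is a distinguished triangle
    \[ \nabla_w(\nu')\sh{w\nu-w\nu'}\longrightarrow\nabla_w(\nu)\longrightarrow Y, \]
    where $Y=\nabla_{ws_{\gamma}}(\nu)$ if $ws_{\gamma}\lessdot w$, and $Y=0$ otherwise.
  \item[(c)] If $ws_i<w$ and $-1\leq\nu_i<0$, then $\nabla_w(\nu)=0$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Part (a) is Lemma~\ref{lem:floors}(a). For (c), choose a reduced word ending in $i$ and note that $\Dm_i\Z_{\nu}$ is a shift of $\Dm_i\Z_{-\omega_i}=0$.

  For (b), take a reduced word $\bi$ for $w$ and let $\gamma=\gamma_k$. Lemma~\ref{lem:floors}(b) gives the triangle with $Y=\Dm_{\bi\setminus k}\Z_{\nu}$, so it remains to show $Y=0$ when $\bi\setminus k$ is not reduced. Let $j<k$ be maximal such that the tail of $\bi\setminus k$ beginning at $i_j$ is not reduced, and put $i=i_j$. The letters after $i_j$ form a reduced word for $u=s_{i_{j+1}}\cdots s_{i_{\ell}}s_{\gamma}$, and $s_iu<u$. By Theorem~\ref{thm:braid}, $\Dm_i\nabla_u(\nu)\cong\Dm_i\Dm_i\nabla_{s_iu}(\nu)$. Since $s_{\gamma}\nu\in\nu+Q$, we have
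  \[ -(s_iu\nu)_i=(u\nu)_i\equiv\pr{\nu}{\gamma_j^{\vee}}\not\equiv 0\pmod{\Z}. \]
  Thus $\Dm_i\nabla_u(\nu)=0$ by Lemma~\ref{lem:square}, and so $Y=0$.
\end{proof}

%
\section{Demazure filtration}
%
\label{sec:flags}

Fix $w\in W$ and dominant weights $\lambda,\mu\in P_{\R}$. We will move from $w\mu$ to $w\mu+\lambda$, perturbing the segment so that it meets the relevant walls one at a time. These walls belong to the finite set of roots
\[ \Phi_w=\bigcup_{v\leq w}\Inv(v^{-1}). \]
Choose $0<c\leq\frac12$ such that no number $\pr{w\mu+\lambda}{v\alpha_i^{\vee}}$, with $v\leq w$ and $i\in I$, is congruent modulo $\Z$ to a point of the interval $(-2c,0)$. Every small $c$ works, and for $\lambda,\mu\in P^+$ we can take $c=\frac12$. Next choose $\epsilon\in P_{\R}$ with all $\epsilon_i>0$ such that the segment
\[ \chi(\tau)=w\mu+\tau\lambda-\epsilon,\qquad 0\leq\tau\leq 1, \]
satisfies the following conditions.
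\begin{enumerate}
\item[(E1)] $|\pr{\epsilon}{v\alpha_i^{\vee}}|<c$ for all $v\leq w$ and $i\in I$.
\item[(E2)] $\lfloor-\pr{\chi(\tau)}{\beta^{\vee}}\rfloor=\lfloor-\pr{\chi(\tau)+\epsilon}{\beta^{\vee}}\rfloor$ for all $\beta\in\Phi_w$ and $\tau\in\{0,1\}$.
\item[(E3)] For each $\tau$, at most one $\beta\in\Phi_w$ has $\pr{\chi(\tau)}{\beta^{\vee}}\in\Z$.
\end{enumerate}

Such $\epsilon$ exist and can be arbitrarily small. Indeed, (E1) and (E2) hold for all small $\epsilon$. By (E2), no $\pr{\chi(\tau)}{\beta^{\vee}}$ is an integer at $\tau=0$ or $1$, so only roots with $\pr{\lambda}{\beta^{\vee}}>0$ can give an integer. If two such roots $\beta\neq\beta'$ give integers $n,n'$ at the same time, then $\epsilon$ lies on the affine hyperplane
\[ \pr{w\mu-\epsilon}{a'\beta^{\vee}-a\beta'^{\vee}}=a'n-an',\qquad a=\pr{\lambda}{\beta^{\vee}},\quad a'=\pr{\lambda}{\beta'^{\vee}} . \]
Hence (E3) holds outside countably many hyperplanes. The \newword{critical times} are the values $0<\tau_1<\cdots<\tau_p<1$ at which some root of $\Phi_w$ gives an integer, and we let $\beta_1,\ldots,\beta_p$ be the corresponding roots.

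\begin{definition}\label{def:path}
  A \newword{folded path} is a subset $A=\{a_1<\cdots<a_m\}$ of $\{1,\ldots,p\}$ such that
  \[ w=v_0\gtrdot v_1\gtrdot\cdots\gtrdot v_m,\qquad\text{where } v_j=s_{\beta_{a_j}}v_{j-1}. \]
  Its \newword{trajectory} $\nu_A:[0,1]\to P_{\R}$ is the continuous piecewise linear map that starts at $w^{-1}\chi(0)$ with velocity $w^{-1}\lambda$ and changes velocity to $v_j^{-1}\lambda$ at the \newword{fold} $\tau_{a_j}$. We put
  \[ v(A)=v_m,\qquad \wt(A)=\nu_A(1)+v_m^{-1}\epsilon,\qquad \zeta(A)=v(A)\,\wt(A). \]
  The path is \newword{dominant} if $\nu_A(\tau)_i>-c$ for all $\tau$ and $i$. Denote the set of dominant folded paths by $\mathcal{A}_w(\lambda,\mu)$.
\end{definition}

\begin{lemma}\label{lem:path}
  From the $j$th fold until the next, $v_j\nu_A(\tau)-\chi(\tau)$ is a constant element of $Q$. If $A$ is dominant, then so is $\wt(A)$. If $\lambda,\mu\in P$, then $\wt(A)\in P$.
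\end{lemma}

\begin{proof}
  The difference is initially $0$ and has derivative $0$ between folds. At a fold with root $\beta$, the point $v_{j-1}\nu_A(\tau)\in\chi(\tau)+Q$ pairs integrally with $\beta^{\vee}$, so $s_{\beta}$ moves it by an element of $Q$. This proves the first claim and gives $\zeta(A)\in w\mu+\lambda+Q$, whence the last claim. It also shows $\wt(A)_i\equiv\pr{w\mu+\lambda}{v(A)\alpha_i^{\vee}}$ modulo $\Z$. If $A$ is dominant, then $\wt(A)_i>-2c$ by (E1), so $\wt(A)_i\geq 0$ by the choice of $c$.
\end{proof}

Say that $X$ is \newword{built from} a finite family of objects if, for some ordering $X_1,\ldots,X_n$ of the family, there are distinguished triangles $Y_{j-1}\to Y_j\to X_j$ with $Y_0=0$ and $Y_n\cong X$. This notion is transitive by the octahedral axiom.

\begin{proposition}\label{prop:built}
  The complex $\nabla_w(\mu)\sh{\lambda}$ is built from the complexes $\nabla_{v(A)}(\wt(A))$ for $A\in\mathcal{A}_w(\lambda,\mu)$.
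\end{proposition}

\begin{proof}
  For a folded path $A$ and a time $\tau$ weakly after all its folds, set
  \[ X_A(\tau)=\nabla_{v(A)}(\nu_A(\tau))\sh{-\chi(\tau)} . \]
  Let $v=v(A)$. For $\gamma\in\Inv(v)$, the root $\beta=-v\gamma$ lies in $\Phi_w$. By Lemma~\ref{lem:path},
  \begin{equation}\label{eq:congruence}
    \pr{\nu_A(\tau)}{\gamma^{\vee}}+\pr{\chi(\tau)}{\beta^{\vee}}\quad\text{is an integer independent of }\tau .
  \end{equation}
  So by Theorem~\ref{thm:wall}(a), $X_A(\tau)$ is constant on every interval that contains no $\tau_a$ with $\beta_a\in\Inv(v^{-1})$. Combining \eqref{eq:congruence} and Theorem~\ref{thm:wall}(a) with (E2) gives
  \begin{equation}\label{eq:ends}
    X_{\emptyset}(0)\cong\nabla_w(\mu)\sh{-w\mu},\qquad
    X_A(1)\cong\nabla_{v(A)}(\wt(A))\sh{-w\mu-\lambda}.
  \end{equation}

  Call $(A,\tau)$ a \emph{node} if $\tau$ is not critical, all folds of $A$ precede $\tau$, and all coordinates $\nu_A(\cdot)_i$ exceed $-c$ on $[0,\tau]$. We claim that for each node, $X_A(\tau)$ is built from the objects $X_{A'}(1)$, where $A'$ runs over the dominant folded paths whose folds before $\tau$ are those of $A$. Since $(\emptyset,0)$ is a node by (E1), the proposition follows from the claim and \eqref{eq:ends}. We induct on the number of critical times after $\tau$. Let $\tau^*$ be the first of these, or $1$ if there are none.

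  Suppose first that some coordinate $\nu_A(\cdot)_i$ reaches $-c$ in $(\tau,\tau^*]$. Then there are no paths $A'$, and we must show $X_A(\tau)=0$. This coordinate is linear and strictly decreasing on the interval, so $\pr{\lambda}{v\alpha_i^{\vee}}<0$. As $\lambda$ is dominant, this forces $vs_i<v$. At some time $\tau'\in[\tau,\tau^*)$ the coordinate lies in $(-c,0)$. Hence $X_A(\tau)\cong X_A(\tau')=0$ by Theorem~\ref{thm:wall}(c).

  Suppose next that no coordinate reaches $-c$. If $\tau^*=1$, then $A'=A$ is the only path and $X_A(\tau)\cong X_A(1)$. Otherwise $\tau^*=\tau_a$ for some $a$. Put $\beta=\beta_a$ and take $\tau'$ slightly larger than $\tau_a$. By continuity $(A,\tau')$ is a node, and so is $(A\cup\{a\},\tau')$ whenever $A\cup\{a\}$ is a folded path, that is, whenever $s_{\beta}v\lessdot v$.

  If $\beta\notin\Inv(v^{-1})$, then $s_{\beta}v>v$ and $X_A(\tau)\cong X_A(\tau')$. If $\beta\in\Inv(v^{-1})$, let $\gamma=-v^{-1}\beta$. By \eqref{eq:congruence} and (E3), $\gamma$ is the only root of $\Inv(v)$ whose coroot pairs integrally with $\nu_A(\tau_a)$. That pairing decreases strictly with time, because $\pr{\lambda}{\beta^{\vee}}>0$. Thus the floors at $\tau$ and $\tau_a$ agree, and the floor for $\gamma$ drops by one at $\tau'$. Since $vs_{\gamma}=s_{\beta}v$, parts (a) and (b) of Theorem~\ref{thm:wall} give $X_A(\tau)\cong X_A(\tau')$ unless $s_{\beta}v\lessdot v$, in which case they give a distinguished triangle
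  \[ X_A(\tau')\longrightarrow X_A(\tau)\longrightarrow X_{A\cup\{a\}}(\tau_a). \]
  Here the last term is isomorphic to $X_{A\cup\{a\}}(\tau')$, since $\beta\notin\Inv((s_{\beta}v)^{-1})$. In every case the claim follows by applying the inductive hypothesis at time $\tau'$.
\end{proof}

The proposition contains its own vanishing theorem.

\begin{corollary}\label{cor:vanishing}
  For every dominant $\mu\in P_{\R}$ and every $w\in W$, the complex $\nabla_w(\mu)$ is concentrated in degree $0$ and is free over $\Z$.
\end{corollary}

\begin{proof}
  We induct on the length of $w$, the case $w=1$ being clear. For $w\neq 1$, take $\lambda=N\sum_i\omega_i$ with $N$ so large that $\wt(\emptyset)=\mu+w^{-1}\lambda$ is not dominant. By Lemma~\ref{lem:path}, each $A\in\mathcal{A}_w(\lambda,\mu)$ is nonempty, so $v(A)<w$, and $\wt(A)$ is dominant. By Proposition~\ref{prop:built} and induction, $\nabla_w(\mu)\sh{\lambda}$ is built from $\Z$-free modules in degree $0$.
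\end{proof}

\begin{definition}
  For $\zeta=w\mu$ with $\mu\in P_{\R}$ dominant, the \newword{real Demazure module} $D_{\zeta}$ is the graded $U^+$-module $\nabla_w(\mu)^{\vee}$. We write $\key_{\zeta}$ for its character.
\end{definition}

This depends only on $\zeta$, since the stabilizer of $\mu$ is generated by the $s_i$ with $\mu_i=0$, and for these $\Dm_i\Z_{\mu}=\Z_{\mu}$. On Euler characteristics, $\Dm_i$ acts by the operator
\begin{equation}\label{eq:pi}
  \pi_ie^{\eta}=e^{s_i\eta}\,\frac{1-e^{(\lfloor\eta_i\rfloor+1)\alpha_i}}{1-e^{\alpha_i}},
\end{equation}
which is the usual Demazure operator when $\eta_i\in\Z$. By Corollary~\ref{cor:vanishing}, we have $\key_{w\mu}=\pi_{i_1}\cdots\pi_{i_{\ell}}e^{\mu}$ for any reduced word for $w$.

Every exponent of $\pi_ie^{\eta}$ lies on the segment from $\eta$ to $s_i\eta$. If $\eta_i\geq 0$, then all signs are positive, $s_i\eta$ occurs, and $\eta$ occurs when $\eta_i\in\Z$. If $\eta_i<0$, then neither endpoint occurs.

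\begin{lemma}\label{lem:weights}
  Let $\zeta=w\mu$ with $\mu\in P_{\R}$ dominant.
  \begin{enumerate}
  \item[(a)] The weights of $D_{\zeta}$ lie in $\zeta+Q^+$, and $\zeta$ has multiplicity one.
  \item[(b)] If $ws_{\gamma}\lessdot w$ and $\pr{\mu}{\gamma^{\vee}}\in\Z$, then $ws_{\gamma}\mu$ is a weight of $D_{\zeta}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  If $f$ has nonnegative coefficients, then \eqref{eq:pi} gives $\pi_if\leq(s_if)\sum_{n\geq 0}e^{n\alpha_i}$ coefficientwise. By Corollary~\ref{cor:vanishing} we may iterate this along a reduced word, obtaining $\key_{\zeta}\leq e^{\zeta}\prod_{\beta\in\Inv(w^{-1})}\sum_{n\geq 0}e^{n\beta}$. It remains to show that $\zeta$ and the weight in (b) occur.

  Expand $\pi_{i_1}\cdots\pi_{i_{\ell}}e^{\mu}$ without collecting terms. All exponents lie in the convex hull of $W\mu$. Since $W\mu\subseteq\mu-\sum_i\R_{\geq 0}\alpha_i$, the point $\mu$, and hence each point of $W\mu$, is an extreme point of this hull. A term with exponent in $W\mu$ therefore arises by choosing an endpoint at every step. All such terms have positive sign and cannot cancel. As the word is reduced and $\mu$ is dominant, we may choose the endpoint $s_i\eta$ at every step, which gives $\zeta$. In (b) we have $\gamma=\gamma_k$ with $\bi\setminus k$ reduced. We may then choose $\eta$ at the $k$th letter and $s_i\eta$ at all others, which gives $ws_{\gamma}\mu$.
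\end{proof}

For integral weights we recover the modules of Section~\ref{sec:modules}. This is part of Mathieu's theory \cite{Mat88,Mat89}, but it is quick to deduce from the complex case.

\begin{proposition}\label{prop:integral}
  If $\mu\in P^+$, then $D_{w\mu}\cong V^{\mu}_w$.
\end{proposition}

\begin{proof}
  By Theorem~\ref{thm:KM}, $D_{w\mu}$ is a lattice in $V^{\mu}_w\otimes\C$, so it suffices to show that it is generated by its weight space of weight $w\mu$. Let $C$ be the quotient of $D_{w\mu}$ by the action of the augmentation ideal of $U^+$. For an algebraically closed field $\Bbbk$, the dual of $C\otimes\Bbbk$ is the space of invariants of the unipotent radical of $B$ in
  \[ \nabla_w(\mu)\otimes\Bbbk\subseteq H^0(Z_{\bi,\Bbbk},\cL(\Bbbk_{\mu})), \]
  where $\bi$ is a reduced word for $w$. The unipotent radical has a dense orbit on $Z_{\bi,\Bbbk}$, so this space has dimension at most one. By Lemma~\ref{lem:weights}(a) we have $C_{w\mu}=\Z$. Thus the other weight spaces of $C$ vanish modulo every prime, and so they are zero. The claim follows by induction on weights.
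\end{proof}

We can now prove the main theorem.

\begin{theorem}\label{thm:main}
  Let $\g$ be any Kac--Moody algebra, let $w\in W$, and let $\lambda,\mu\in P_{\R}$ be dominant. Then $\Z_{\lambda}\otimes D_{w\mu}$ has a filtration by graded $U^+$-submodules whose quotients are the modules $D_{\zeta(A)}$, one for each $A\in\mathcal{A}_w(\lambda,\mu)$.

  In particular, for $\lambda,\mu\in P^+$, the module $\Z_{\lambda}\otimes V^{\mu}_w$ has a Demazure flag with quotients $V^{\wt(A)}_{v(A)}$. The same holds over every commutative ring.
\end{theorem}

\begin{proof}
  By Lemma~\ref{lem:path} and Corollary~\ref{cor:vanishing}, all complexes in Proposition~\ref{prop:built} are $\Z$-free modules in degree $0$. The triangles are therefore short exact sequences that split over $\Z$, and they remain exact on taking duals and extending scalars. The integral case follows from Proposition~\ref{prop:integral}.
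\end{proof}

For $J\subseteq I$, let $\g_J$ be the Levi subalgebra generated by the Cartan subalgebra and the $e_j,f_j$ with $j\in J$. It need not be of finite type. A large twist in the directions outside $J$ turns Theorem~\ref{thm:main} into a branching rule.

\begin{theorem}\label{thm:levi}
  Let $J\subseteq I$, let $\mu\in P_{\R}$ be dominant, and let $\lambda=N\sum_{i\notin J}\omega_i$ with $N$ sufficiently large. Then $v(A)\in W_J$ for all $A\in\mathcal{A}_w(\lambda,\mu)$.

  If $\mu\in P^+$ and $N$ is an integer, then $V^{\mu}_w$ has a filtration by graded $U^+$-submodules whose quotients are the Demazure modules for $\g_J$ with highest weight $\wt(A)-\lambda$ and Weyl group element $v(A)$, one for each $A\in\mathcal{A}_w(\lambda,\mu)$. In particular, every affine Demazure module has a finite Demazure flag, over every commutative ring.
\end{theorem}

\begin{proof}
  Take $N>0$ with $N+\pr{\eta}{\beta^{\vee}}>0$ for all weights $\eta$ of $D_{w\mu}$ and all $\beta\in\Phi_w$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:weights}(a), $\zeta(A)=\lambda+\eta$ for such a weight $\eta$. If $v(A)\notin W_J$, then some $\beta\in\Inv(v(A)^{-1})$ is not a root of $\g_J$. For this root $\pr{\lambda}{\beta^{\vee}}\geq N$, so $\pr{\zeta(A)}{\beta^{\vee}}>0$. But $\pr{\zeta(A)}{\beta^{\vee}}=\pr{\wt(A)}{v(A)^{-1}\beta^{\vee}}\leq 0$, a contradiction.

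  Now let $v\in W_J$ and $\nu\in P^+$. The weights of $V^{\nu}_v$ lie between $v\nu$ and $\nu$, so the divided powers of $e_i$ with $i\notin J$ act by zero. Hence $V^{\nu}_v$ is a quotient of the Demazure module for $\g_J$ attached to $\nu$ and $v$. Both are $\Z$-free, with characters given by the same product of operators $\pi_j$, so they are isomorphic. It remains to shift the flag of Theorem~\ref{thm:main} by $-\lambda$, which is a character of $\g_J$. For $\g$ affine, any proper subset $J$ is of finite type.
\end{proof}

For example, let $\g=\widehat{\mathfrak{sl}}_3$, $w=s_1s_2s_0$, $\mu=\omega_0$ and $\lambda=2\omega_0$. The only root of $\Inv(w^{-1})$ involving $\alpha_0$ is $\beta=\alpha_0+2\alpha_1+\alpha_2$, and $s_{\beta}w=s_1s_2$. This root is critical once near $\tau=0$ and once near $\tau=\frac12$, and after either fold no further fold is possible. Fig.~\ref{fig:paths} shows the three folded paths. Two are dominant, and they give finite Demazure modules of ranks $1$ and $5$. These match the two finite components of the crystal on semistandard key tabloids of shape $(0,2,1)$ drawn in \cite{AG20}.

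\begin{figure}[ht]
  \begin{center}
    \begin{tikzpicture}[xscale=4,yscale=0.6]
      \draw[->] (0,0) -- (1.1,0) node[right] {$\tau$};
      \draw[->] (0,-1.2) -- (0,3.3);
      \draw[thick,blue] (0,1) -- (1,3);
      \draw[thick,purple] (0,1) -- (0.5,0) -- (1,1);
      \draw[thick,dashed] (0.5,0) -- (1,-1);
      \node[left] at (0,1) {$1$};
      \node[left] at (0,0) {$0$};
      \node[right] at (1,3) {$3\omega_0$};
      \node[right] at (1,1) {$3\omega_0-\alpha_0$};
      \node[right] at (1,-1) {$3\omega_0-2\alpha_0$};
    \end{tikzpicture}
  \end{center}
  \caption{\label{fig:paths}The coordinate $\nu_A(\tau)_0$ of the three folded paths as $\epsilon\to 0$, labeled by $\wt(A)$. The dashed path is not dominant.}
\end{figure}

Theorem~\ref{thm:main} extends to the generalized Demazure modules of \cite{LLM02}, viewed as duals of spaces of sections on Bott--Samelson schemes.

\begin{corollary}
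  Any complex obtained from $\Z$ by applying functors $\Dm_i$ and shifts by elements of $P^+$, in any order, is a $\Z$-free module in degree $0$. Its dual has a Demazure flag, and so has a Demazure flag for every $\g_J$.
\end{corollary}

\begin{proof}
  The class of complexes built from the $\nabla_v(\nu)$ with $\nu\in P^+$ is closed under these shifts by Proposition~\ref{prop:built}. It is closed under $\Dm_i$, because $\Dm_i\nabla_v(\nu)$ is $\nabla_{s_iv}(\nu)$ if $s_iv>v$, and is $\nabla_v(\nu)$ otherwise by Proposition~\ref{prop:basic}(b). Now use Corollary~\ref{cor:vanishing}, Proposition~\ref{prop:integral} and Theorem~\ref{thm:levi}.
\end{proof}

%
\section{Characters}
%
\label{sec:characters}

From now on $\g$ is affine and not of type $A_{2n}^{(2)}$, and $r$ is as in the introduction. We follow the conventions of \cite{Kac90}. Thus $P=\bar{P}\oplus\Z\Lambda_0\oplus\Z\delta$, where $\bar{P}$ is the weight lattice of the finite algebra on the nodes $I\setminus\{0\}$ and $\Lambda_0=\omega_0$. The invariant form satisfies
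\begin{equation}\label{eq:norm}
  |\xi+k\Lambda_0+n\delta|^2=|\xi|^2+2kn\qquad(\xi\in\bar{P}).
\end{equation}
The shortest roots have squared length $2/r$. If $K$ is the canonical central element, then $(\alpha+n\delta)^{\vee}=\alpha^{\vee}+\frac{2n}{|\alpha|^2}K$, and the list of roots in \cite[\S6.3]{Kac90} shows that the set of coroots is stable under translation by $rK$.

Write $x^{\xi}=e^{\xi}$ for $\xi\in\bar{P}$, and $q=e^{\delta}$. Every real weight of positive level is conjugate to a dominant one. So for $\xi\in\bar{P}$ and real $k>0$, we can define the \newword{level $k$ Demazure character}
\[ \key^{(k)}_{\xi}=e^{-k\Lambda_0}\,\key_{\xi+k\Lambda_0}. \]
By Lemma~\ref{lem:weights}(a), it is a polynomial in $q$ and the $x^{\eta}$ with nonnegative coefficients. We first show that it is constant for small $k$, using a familiar test for covers.

\begin{lemma}\label{lem:cover}
  Let $\gamma\in\Inv(v)$. Then $vs_{\gamma}\lessdot v$ if and only if $\gamma$ is the only root $\gamma'$ such that $\gamma'$ and $-s_{\gamma}\gamma'$ both lie in $\Inv(v)$.
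\end{lemma}

\begin{proof}
  The reflection $s_{\gamma}$ permutes the positive roots outside $\Inv(s_{\gamma})$, so $\ell(v)-\ell(vs_{\gamma})$ is the sum over $\gamma'\in\Inv(s_{\gamma})$ of
  \[ [\gamma'\in\Inv(v)]+[-s_{\gamma}\gamma'\in\Inv(v)]-1, \]
  where a bracket is $1$ if its statement holds and $0$ otherwise. Since $\gamma'-s_{\gamma}\gamma'$ is a positive multiple of $\gamma$, at least one bracket is $1$. Hence $\ell(v)-\ell(vs_{\gamma})$ counts the roots $\gamma'$ in the statement.
\end{proof}

\begin{proposition}\label{prop:constant}
  For $\xi\in\bar{P}$, the character $\key_{\xi}^{(k)}$ is the same for all $0<k\leq 1/r$.
\end{proposition}

\begin{proof}
  Let $0<k<k'<1/r$. We apply Theorem~\ref{thm:main} with $w\mu=\xi+k\Lambda_0$ and $\lambda=(k'-k)\Lambda_0$. Choose $c$ so small that any $\nu$ with all $\nu_i>-c$ pairs to more than $rk'-1$ with every positive coroot of the form $\gamma^{\vee}$ or $rK-\gamma^{\vee}$, where $\gamma\in\Inv(v)$ and $v\leq w$. Choose $\epsilon$ so small that $\pr{\epsilon}{\beta^{\vee}}<k$ for all $\beta\in\Phi_w$.

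  Consider a fold of a dominant path $A$ from $v$ to $s_{\beta}v$ at time $\tau$. Put $\nu=\nu_A(\tau)$ and $\gamma=-v^{-1}\beta$. At this fold the difference in Lemma~\ref{lem:path} changes by $d\beta$, where $d=\pr{\nu}{\gamma^{\vee}}$ is an integer. We claim $d=0$.

  Let $n=\pr{\Lambda_0}{\beta^{\vee}}$, which is at least $1$ since $\tau$ is critical. The number
  \[ \pr{\chi(\tau)-\xi}{\beta^{\vee}}=n(k+\tau(k'-k))-\pr{\epsilon}{\beta^{\vee}} \]
  is a positive integer, so $nk'>1$ and $n>r$. Thus $\beta^{\vee}-rK$ is a positive coroot. If $\gamma^{\vee}-rK$ were positive too, then the two roots with coroots $\gamma^{\vee}\pm rK$ would lie in $\Inv(v)$ and be exchanged by $-s_{\gamma}$, contradicting Lemma~\ref{lem:cover}. So $rK-\gamma^{\vee}$ is positive. Since $\pr{\nu}{K}=\pr{\chi(\tau)}{K}<k'$, we get
  \[ -1<rk'-1<d=r\pr{\nu}{K}-\pr{\nu}{rK-\gamma^{\vee}}<rk'+(1-rk')=1, \]
  proving the claim. Hence every dominant path has $\zeta(A)=\xi+k'\Lambda_0$. This weight has multiplicity one in $D_{w\mu}\sh{\lambda}$, so there is exactly one such path, and $\key^{(k)}_{\xi}=\key^{(k')}_{\xi}$.

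  Finally, the chambers are locally finite at positive level. So there is a single $w$ with $w^{-1}(\xi+k\Lambda_0)$ dominant for all $k$ in some interval $[k_0,1/r]$ with $k_0<1/r$. For $\gamma\in\Inv(w)$, the pairing of this weight with $\gamma^{\vee}$ is weakly decreasing in $k$. Its floor for $k$ slightly less than $1/r$ therefore equals its floor at $1/r$, and Theorem~\ref{thm:wall}(a) applies.
\end{proof}

Next we prove an orthogonality relation. Let $\rho=\sum_i\omega_i$, and let
\[ R=\prod_{\alpha>0}(1-e^{\alpha})^{\mathrm{mult}\,\alpha}=\sum_{u\in W}(-1)^{\ell(u)}e^{\rho-u\rho} \]
be the Weyl--Kac denominator \cite[\S10.4]{Kac90}, where the product includes the imaginary roots.

\begin{lemma}\label{lem:orthogonal}
  Let $\zeta=w\mu$ with $\mu\in P_{\R}$ dominant, and let $\eta\in P_{\R}$. If $e^{\eta}$ occurs in $\key_{\zeta}$, then $|\eta|^2\leq|\zeta|^2$. If $e^{\eta}$ occurs in $\key_{\zeta}R$, then $|\eta|^2\geq|\zeta|^2$.
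\end{lemma}

\begin{proof}
  The norm is convex on the segment from $\eta$ to $s_i\eta$ and takes equal values at its ends. So the operators $\pi_i$ never increase the norms of exponents, which gives the first claim.

  For finite sums of exponentials $f$ and $g$, let $\{f,g\}$ be the coefficient of $e^0$ in $fgR$. We check that $\pi_i$ is self-adjoint. The series $R'=R/(1-e^{\alpha_i})$ is $s_i$-invariant. Given $\eta$ and $\eta'$, put $\sigma=s_i\eta+\eta'$. By \eqref{eq:pi}, the numbers $\{\pi_ie^{\eta},e^{\eta'}\}$ and $\{e^{\eta},\pi_ie^{\eta'}\}$ are the coefficients of $e^0$ in
  \[ R'\big(e^{\sigma}-e^{\sigma+(\lfloor\eta_i\rfloor+1)\alpha_i}\big)
  \qquad\text{and}\qquad
  R'\big(e^{s_i\sigma}-e^{s_i\sigma+(\lfloor\eta'_i\rfloor+1)\alpha_i}\big). \]
  Both vanish unless $\sigma\in Q$. In that case $\sigma_i=\eta'_i-\eta_i$ is an integer, and so equals $\lfloor\eta'_i\rfloor-\lfloor\eta_i\rfloor$. The second terms then coincide, and the first terms have equal constant coefficients by invariance.

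  Thus the coefficient of $e^{\eta}$ in $\key_{\zeta}R$ is $\{e^{\mu},\pi_{i_{\ell}}\cdots\pi_{i_1}e^{-\eta}\}$. If it is nonzero, then $|\mu+\rho-u\rho|^2\leq|\eta|^2$ for some $u\in W$. As $\rho-u\rho\in Q^+$ and $|\rho-u\rho|^2=2(\rho,\rho-u\rho)$, we conclude
  \[ |\eta|^2\geq|\mu|^2+2(\mu+\rho,\rho-u\rho)\geq|\mu|^2=|\zeta|^2 . \qedhere \]
\end{proof}

We recall what we need about the \newword{nonsymmetric Macdonald polynomials} $E_{\xi}(x;q,t)$ attached to the roots of $\g$, for $\xi\in\bar{P}$; see \cite[Ch.~5]{Mac03}. Let
\[ \Delta(q,t)=\prod_{\alpha>0\text{ real}}\frac{1-e^{\alpha}}{1-te^{\alpha}} . \]
The $E_{\xi}$ are orthogonal for the form that pairs $f$ with $x^{\eta}$ to the coefficient of $x^{\eta}$ in $f\Delta(q,t)$. They are unitriangular in the monomials for an order in which $\eta\prec\xi$ implies $|\eta|\leq|\xi|$, with strict inequality when $\xi$ is dominant for the finite algebra. At $t=0$ they satisfy
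\begin{equation}\label{eq:recursion}
  E_{s_i\xi}(x;q,0)=\pi_iE_{\xi}(x;q,0)\qquad\text{for } i\neq 0 \text{ and } \xi_i>0 ;
\end{equation}
see \cite{Ion03} for the twisted types and \cite[Appendix~A]{LNSSS17} for the untwisted types.

\begin{theorem}\label{thm:mac}
  Let $k>0$ be real. Then $E_{\xi}(x;q,0)=\key^{(k)}_{\xi}$ for all $\xi\in\bar{P}$ if and only if $k\leq 1/r$.
\end{theorem}

\begin{proof}
  Suppose $k\leq 1/r$. The characters $\key_{\xi}^{(k)}$ also satisfy \eqref{eq:recursion}, so we may assume that $\xi$ is dominant for the finite algebra. Let $S$ be the finite set of $\eta\in\bar{P}$ with $|\eta|<|\xi|$. The $E_{\eta}$ and the $x^{\eta}$ for $\eta\in S$ have the same span. Hence $F=E_{\xi}(x;q,t)$ satisfies
  \begin{equation}\label{eq:system}
    F\in x^{\xi}+\mathrm{span}\{x^{\eta}\mid\eta\in S\},\qquad
    x^{\eta}\text{ does not occur in }F\Delta(q,t)\text{ for }\eta\in S .
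  \end{equation}
  This is a square linear system over $\Z[[q,t]]$. At $q=t=0$ its matrix is unitriangular, since $\Delta(0,0)$ is the finite Weyl denominator. So it has a unique solution, which lies over $\Z[[q,t]]$, and $E_{\xi}(x;q,0)$ is the unique solution of \eqref{eq:system} at $t=0$.

  We check that $F=\key_{\xi}^{(k)}$ is a solution. Suppose $q^nx^{\eta}$ occurs in $F$. Then $n\geq 0$ by Lemma~\ref{lem:weights}(a), and $|\eta|^2+2kn\leq|\xi|^2$ by Lemma~\ref{lem:orthogonal} and \eqref{eq:norm}. If $n>0$, then $\eta\in S$. If $n=0$, then $\eta-\xi$ is a sum of finite positive roots, which together with $|\eta|\leq|\xi|$ forces $\eta=\xi$. This term has coefficient one, so the first condition holds.

  Next let $\eta\in S$ and $n\geq 0$. By Proposition~\ref{prop:constant}, we may decrease $k$ without changing $F$ until $|\eta|^2+2kn<|\xi|^2$. By Lemma~\ref{lem:orthogonal}, $q^nx^{\eta}$ does not occur in $FR$. Since $R$ and $\Delta(q,0)$ differ by a unit of $\Z[[q]]$, the second condition holds as well.

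  For the converse, let $\alpha_j$ with $j\neq 0$ be a simple root of squared length $2/r$, and let $\xi\in\bar{P}$ be dominant for the finite algebra with $\xi_j=2$. Write $\zeta=\xi+\frac1r\Lambda_0=w\mu$ with $\mu$ dominant and $w$ of minimal length. Then $\Inv(w^{-1})$ consists of the positive roots whose coroots pair negatively with $\zeta$. Each has the form $n\delta-\alpha$, with $n\geq 1$ and $\alpha$ a finite positive root. One of them is $\beta=\delta-\alpha_j$, for which $\pr{\zeta}{\beta^{\vee}}=-1$. If two of them add up to a multiple of $\beta$, then both have $\alpha=\alpha_j$, and so both equal $\beta$. Hence $s_{\beta}w\lessdot w$ by Lemma~\ref{lem:cover} applied to $w^{-1}$, and $\zeta+\beta$ is a weight of $D_{\zeta}$ by Lemma~\ref{lem:weights}(b). That is, $qx^{\xi-\alpha_j}$ occurs in $\key^{(1/r)}_{\xi}=E_{\xi}(x;q,0)$. If it also occurs in $\key_{\xi}^{(k)}$, then Lemma~\ref{lem:orthogonal} gives $2k\leq|\xi|^2-|\xi-\alpha_j|^2=2/r$.
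\end{proof}

When $r=1$, the case $k=1$ is the theorem of Sanderson and Ion. For every $r$, raising the level from $1/r$ gives positive formulas.

\begin{corollary}\label{cor:key}
  Let $\xi\in\bar{P}$ and $k\geq 1/r$. Write $\xi+\frac1r\Lambda_0=w\mu$ with $\mu$ dominant, and let $\lambda=(k-\frac1r)\Lambda_0$. Then
  \[ E_{\xi}(x;q,0)=\sum_{A\in\mathcal{A}_w(\lambda,\mu)}q^{n(A)}\,\key^{(k)}_{\eta(A)}, \]
  where $\eta(A)\in\bar{P}$ and $n(A)\in\Z_{\geq 0}$ are defined by $\zeta(A)=\eta(A)+k\Lambda_0+n(A)\delta$. For $k$ sufficiently large, each $\key^{(k)}_{\eta(A)}$ in this sum is the finite Demazure character with extremal weight $\eta(A)$.
\end{corollary}

\begin{proof}
  Take characters in Theorem~\ref{thm:main} and use Theorem~\ref{thm:mac}. We have $\zeta(A)\in\xi+k\Lambda_0+Q^+$ by Lemma~\ref{lem:weights}(a), so $n(A)\geq 0$. The last statement is Theorem~\ref{thm:levi} with $J=I\setminus\{0\}$.
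\end{proof}

For example, take the untwisted algebra of type $B_2$, with $\alpha_1=(1,-1)$, $\alpha_2=(0,1)$ and $\alpha_0=\delta-(1,1)$. Here $r=2$, and $(1,1)+\frac12\Lambda_0=s_0s_2s_1s_2s_0(\frac12\Lambda_0+2\delta)$. Applying \eqref{eq:pi} five times gives
\[ E_{(1,1)}(x;q,0)=\key^{(1/2)}_{(1,1)}=x_1x_2+q(x_1+x_2+1). \]
At level one this splits as $\key^{(1)}_{(1,1)}+q\key^{(1)}_{(0,1)}$, with $\key^{(1)}_{(1,1)}=x_1x_2+q$ and $\key^{(1)}_{(0,1)}=x_1+x_2$. At large level the first summand splits again, leaving the three finite Demazure characters $x_1x_2$, $x_1+x_2$ and $1$ in degrees $0$, $1$ and $1$.

\end{document}
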